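\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\BR}{\underline{\mathrm R}}
\newcommand{\TR}{\mathrm R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}

\title{Explicit tensors of border rank beyond $3n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
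We give explicit complex $n\times n\times n$ tensors whose border rank is at
least $\frac{5+\sqrt5}{2}n-o(n)\approx3.618n$, and explicit tensors whose rank
is at least $4n-o(n)$. The earlier records were $3n-o(n)$, due to Lovitz for
border rank and to Alexeev--Forbes--Tsimerman for rank. This answers both parts
of Lovitz's question whether $3n$ can be exceeded. Our border rank bound holds
for every tensor with a three-factor version of quantum expansion. Its proof
rescales a hypothetical decomposition and compares two trace inequalities.
\end{abstract}

\section{Introduction}

The \emph{rank} $\TR(T)$ of a tensor $T\in(\CC^n)^{\otimes3}$ is the least $r$
such that $T=\sum_{i=1}^r x_i\otimes y_i\otimes z_i$. Its \emph{border rank}
$\BR(T)$ is the least $r$ such that every neighbourhood of $T$ contains a
tensor of rank at most $r$. These numbers measure the exact and approximate
bilinear complexity of the map defined by $T$~\cite{BCS}. Both have order $n^2$
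for a generic tensor, but only linear lower bounds are known for explicit ones.
As in~\cite{LM,Lovitz}, a sequence of integer tensors is called
\emph{polynomial-time explicit} if its $n$th member can be written out by a
deterministic algorithm in time $n^{O(1)}$.

For rank, Alexeev, Forbes and Tsimerman~\cite{AFT} reached $3n-O(\log n)$. For
border rank, Landsberg and Micha{\l}ek~\cite{LM} reached $2.02n$, and
Lovitz~\cite[Theorem~1.1]{Lovitz} recently reached $3n-11n^{3/4}$. In Lovitz's
proof, substitution accounts for about $n$ terms and a Koszul flattening for
about $2n$. He also showed that no linear flattening certifies more than
$2n-1$~\cite[Theorem~1.2]{Lovitz}, so this combination of methods stops at
$3n$. His first open question asks for explicit tensors of border rank, or even
rank, above $3n$.

Our main result provides such tensors.

\begin{theorem}\label{thm:border}
There are polynomial-time explicit tensors $T_n\in(\CC^n)^{\otimes3}$ with
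\[
 \BR(T_n)\ge\frac{5+\sqrt5}{2}\,n-o(n).
\]
\end{theorem}

For rank we can go further.

\begin{theorem}\label{thm:rank}
There are polynomial-time explicit tensors $T'_n\in(\CC^n)^{\otimes3}$ with
\[
 \TR(T'_n)\ge4n-o(n).
\]
\end{theorem}

The entries of $T_n$ and $T'_n$ have absolute value at most $\log n$. The
construction includes an exhaustive search for a component of logarithmic size,
and as a result the relative errors decay very slowly. If that component is
fixed once and for all, we obtain tensors with $O(n)$ nonzero entries, all
bounded, and with border rank at least $3.6n$ for large $n$.

Both theorems rest on the following property. Here $\|\cdot\|_\infty$ is the
operator norm and $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

\begin{definition}\label{def:mixing}
A tensor $T\in(\CC^n)^{\otimes3}$ is \emph{$\lambda$-mixing} if, for all
$P,Y,Z\in\Mat_n(\CC)$,
\[
 \left|\langle T,(P\otimes Y\otimes Z)T\rangle
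       -\frac{\tr P\,\tr Y\,\tr Z}{n^2}\right|
 \le\lambda\|P\|_\infty\|Y\|_2\|Z\|_2 .
\]
\end{definition}

For $P=I$ this is the quantum expander condition~\cite{BT,Hastings} on the
slices of $T$. Quantum expansion implies dimension expansion~\cite{LZ}, from
which Dvir~\cite{Dvir} derived rank bounds approaching $2n$. We use the
analytic inequality itself, which turns out to give more.

\begin{theorem}\label{thm:criterion}
For every $c<(5+\sqrt5)/2$ there are $\lambda>0$ and $n_0$ such that every
$\lambda$-mixing $T\in(\CC^n)^{\otimes3}$ with $n\ge n_0$ satisfies
$\BR(T)>cn$.
\end{theorem}

\subsection{Proof overviews}

\subsubsection*{Proof overview for Theorems~\ref{thm:border}
and~\ref{thm:criterion}}

To obtain mixing tensors, we place small pseudorandom sign tensors on the
triples $(x,gx,hx)$, where $x\in\mathbb P^1(\mathbb F_p)$ and $g,h$ are short
words in generators of $\SL_2(\mathbb F_p)$. This is the familiar device of
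combining a small inner object with a large expander.

The lower bound begins with substitution, as in~\cite{LM,Lovitz}. It removes
almost $n$ terms from a decomposition, and the remaining slices have the form
$U_0D_aV_0$ with $D_a$ diagonal of size $r$. This commuting-matrix viewpoint
goes back to Strassen~\cite{Strassen}; see also Koiran~\cite{Koiran}. We must
show that $r\ge\frac{3+\sqrt5}{2}n-o(n)$.

The matrices in an approximate decomposition can be arbitrarily large, so the
mixing inequality cannot be applied to them directly. We therefore rescale the
diagram
\[
 \CC^r\xrightarrow{\ D_b\ }\CC^r\xrightarrow{\ U_0D_a\ }\CC^n,
\]
together with the map $V_0$ into its middle space, in the manner of
Kempf--Ness~\cite{KN} and King~\cite{King}. The result is a system of matrices
$N_b,M_a,V$ of controlled norm that still satisfies $M_aN_b=M_bN_a$ exactly.
We then estimate $\mu=\sum_a\|M_a\|_2^2$ in two ways. Commutativity and
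Cauchy--Schwarz give, up to a small error,
\[
 \mu\le\frac{r}{1+\sqrt{r/n}}.
\]
This is a metric analogue of Pl\"unnecke's inequality for products of
subspaces~\cite{Lecouvey}. On the other hand, mixing forces $\mu$ to be close
to $n$. Hence $\sqrt{r/n}$ is asymptotically at least the golden ratio.
Scaling followed by a fourth-moment estimate also appears in Lovitz's proof of
his barrier. There it is applied to a flattening, and here to a decomposition.

\subsubsection*{Proof overview for Theorem~\ref{thm:rank}}

We add two thin restrictions of a mixing tensor, sharing only the third factor.
The sum has a zero block of almost full size. If there are substantially fewer
than $4n$ terms, two slices of the zero block produce many linear relations
among the forms in the second factor, and likewise in the third. This count is
modelled on the proof of Castelnuovo's lemma~\cite[Chapter~4]{GH}; see
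\cite{MZ} for related results on coordinatewise products of subspaces. The
relations force an identity $T(x,y,z')=T(x,y',z)$ on large spaces of pairs
$(y,y')$ and $(z,z')$, and mixing excludes it.

\subsection{Open questions}

\begin{enumerate}
\item Is there an explicit tensor of superlinear rank or border rank? We do not
obtain one. It would suffice to prove Theorem~\ref{thm:criterion} for every
constant $c$. The value of our constant comes from Lemma~\ref{lem:trace}.
\item Do the two bounds hold in positive characteristic? Our proofs depend on
Hermitian positivity.
\item Can the exhaustive search be replaced by a closed formula, with
$\lambda=n^{-\Omega(1)}$?
\end{enumerate}

\subsection{Organization}

Section~\ref{sec:background} fixes notation and states the results we quote.
Section~\ref{sec:construction} constructs mixing tensors.
Section~\ref{sec:border} proves Theorems~\ref{thm:criterion}
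and~\ref{thm:border}, and Section~\ref{sec:rank} proves
Theorem~\ref{thm:rank}.

\section{Background}\label{sec:background}

Inner products are conjugate-linear in the first argument, and
$\langle X,Y\rangle=\tr(X^\dagger Y)$ for matrices. For a finite family
$s=(s_a)$ of matrices of equal size, let $\Gamma(s)$ be the positive
semidefinite matrix with entries $\tr(s_as_b^\dagger)$. Then
\[
 \tr\Gamma(s)=\sum_a\|s_a\|_2^2,\qquad
 \|\Gamma(s)\|_\infty=\max_{\|u\|=1}\Bigl\|\sum_au_as_a\Bigr\|_2^2 .
\]
Expanding traces gives
$\sum_{a,b}\|s_b^\dagger s_a\|_2^2=\|\sum_as_as_a^\dagger\|_2^2$. So for two
families with the same index set, Cauchy--Schwarz yields
\begin{equation}\label{eq:cs}
 \sum_{a,b}\|s_b^\dagger s_a\|_2\,\|t_at_b^\dagger\|_2
 \le\Bigl\|\sum_as_as_a^\dagger\Bigr\|_2\,
    \Bigl\|\sum_at_a^\dagger t_a\Bigr\|_2 .
\end{equation}

The \emph{slices} of $T\in(\CC^n)^{\otimes3}$ are the matrices
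$X_a=(T_{ajl})_{j,l}$. For any family $(X_b)$ and any matrix $G$ of suitable
width, write $X^G_a=\sum_bG_{ab}X_b$. Suppose that $T$ is $\lambda$-mixing and
$\|G\|_\infty\le1$. Definition~\ref{def:mixing}, applied to $G^\dagger G$, $Y$
and $Z^{\mathsf T}$, becomes
\begin{equation}\label{eq:slices}
 \left|\sum_a\tr\bigl((X_a^G)^\dagger YX_a^GZ\bigr)
   -\frac{\|G\|_2^2}{n^2}\tr Y\,\tr Z\right|\le\lambda\|Y\|_2\|Z\|_2 .
\end{equation}
Taking $P=Y=Z=I$ also shows that $\|T\|^2\le(1+\lambda)n$.

We quote three classical results.

\begin{proposition}[Oppenheim's inequality; {\cite[Section~7.8]{HJ}}]
\label{prop:oppenheim}
If $A$ and $B$ are positive semidefinite matrices of the same size, their
entrywise product satisfies $\det(A\circ B)\ge\det A\cdot\prod_iB_{ii}$.
\end{proposition}

Let $\Sigma$ consist of the five integer matrices $I$,
$\left(\begin{smallmatrix}1&\pm1\\0&1\end{smallmatrix}\right)$ and
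$\left(\begin{smallmatrix}1&0\\\pm1&1\end{smallmatrix}\right)$. By Selberg's
theorem, the Cayley graphs of $\SL_2(\mathbb F_p)$ with respect to $\Sigma$ are
expanders. Since $I\in\Sigma$ keeps their spectra away from $-1$, this can be
stated as follows.

\begin{proposition}[{\cite[Section~4.4]{Lubotzky}}]\label{prop:selberg}
There is an absolute constant $\theta<1$ such that, for every prime $p$ and
every unitary representation $\pi$ of $\SL_2(\mathbb F_p)$, the operator
$\frac15\sum_{g\in\Sigma}\pi(g)$ has norm at most $\theta$ on the orthogonal
complement of the invariant vectors.
\end{proposition}

\begin{proposition}[Hilbert--Mumford criterion; {\cite[Chapter~2]{MFK}}]
\label{prop:hm}
Let $w$ be a vector in a finite-dimensional rational representation of
$\SL_2(\CC)$. If, for every nontrivial algebraic one-parameter subgroup
$\CC^*\to\SL_2(\CC)$, the vector $w$ has nonzero components of both positive
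and negative weight, then its orbit is closed.
\end{proposition}

\section{An explicit construction}\label{sec:construction}

We start with the small sign tensors.

\begin{lemma}\label{lem:inner}
For every integer $d\ge1$ and every $\xi>0$ there are an integer $q$ and
tensors $S_1,\dots,S_d\in\{\pm1\}^{q\times q\times q}$ such that, for all $i,j$
and all $P,Y,Z\in\Mat_q(\CC)$,
\begin{equation}\label{eq:inner}
 \bigl|\langle S_i,(P\otimes Y\otimes Z)S_j\rangle
       -\delta_{ij}\tr P\,\tr Y\,\tr Z\bigr|
 \le\xi q^2\|P\|_\infty\|Y\|_2\|Z\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
We use a standard estimate twice. Let $f_u$ be trilinear forms on three complex
normed spaces of dimension $D$, and suppose that $\sum_u|f_u|^2\le s^2$
pointwise on the product of the unit balls. For independent uniform signs
$\varepsilon_u$,
\begin{equation}\label{eq:net}
 \mathbb E\Bigl\|\sum_u\varepsilon_uf_u\Bigr\|=O(s\sqrt D).
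\end{equation}
Indeed, each ball has a $\frac16$-net of size at most $13^{2D}$, and the norm
of a trilinear form is at most twice its maximum on the three nets.
Hoeffding's inequality and a union bound then give~\eqref{eq:net}.

Let $S,S'$ be independent uniform sign tensors, and let $\|S\|_{\rm inj}$ be
the norm of $S$ as a trilinear form on Euclidean spaces. By~\eqref{eq:net},
$\mathbb E\|S\|_{\rm inj}=O(\sqrt q)$. If $Y_j$ and $Z_l$ are the rows of $Y$
and $Z$, then
\[
 \|(P\otimes Y\otimes Z)S\|^2
 \le\|P\|_\infty^2\sum_{j,l}\|S(\cdot,Y_j,Z_l)\|^2
 \le\|S\|_{\rm inj}^2\|P\|_\infty^2\|Y\|_2^2\|Z\|_2^2 .
\]
Put $B=P\otimes Y\otimes Z$, and measure trilinear forms in $(P,Y,Z)$ using the
three norms in~\eqref{eq:inner}. Conditioning on $S$ and
applying~\eqref{eq:net} with $D=q^2$ shows that the form
$\langle S',BS\rangle$ has expected norm $O(q^{3/2})$.

The case $i=j$ follows by decoupling~\cite[Section~6.1]{Vershynin}. For a
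uniformly random set $\mathcal U$ of positions,
\[
 \langle S,BS\rangle-\tr B
 =4\,\mathbb E_{\mathcal U}
   \sum_{u\in\mathcal U,\ v\notin\mathcal U}B_{uv}S_uS_v .
\]
For fixed $\mathcal U$, the inner sum is distributed, as a form, like the
conditional expectation of $\langle S',BS\rangle$ given
$(S'_u)_{u\in\mathcal U}$ and $(S_v)_{v\notin\mathcal U}$. By Jensen's
inequality the left side also has expected norm $O(q^{3/2})$.

For independent $S_1,\dots,S_d$, the norms of the $d^2$ forms
in~\eqref{eq:inner} therefore have expected sum $O(d^2q^{3/2})$. This is below
$\xi q^2$ for large $q$.
\end{proof}

\subsection{The tensor and its mixing parameter}

Fix $\ell\ge1$. Apply Lemma~\ref{lem:inner} with $d=25^\ell$ and
$\xi=1/(\ell d)$, and index the resulting tensors $S_{g,h}$ by pairs of words
$g,h\in\Sigma^\ell$. For a prime $p$, these words act on
$\Omega=\mathbb P^1(\mathbb F_p)$, which has $m=p+1$ points. Define
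\begin{equation}\label{eq:tensor}
 T_{\ell,p}=\sum_{g,h\in\Sigma^\ell}\ \sum_{x\in\Omega}
   S_{g,h}\boxtimes(e_x\otimes e_{gx}\otimes e_{hx})
 \in(\CC^q\otimes\CC^\Omega)^{\otimes3},
\end{equation}
where $\boxtimes$ is the factorwise tensor product.

\begin{lemma}\label{lem:mixing}
The tensor $T_{\ell,p}/(q\sqrt d)$ is $\lambda$-mixing for
$\lambda=1/\ell+2\theta^\ell+4/\sqrt m$.
\end{lemma}

\begin{proof}
Let $\|P\|_\infty=\|Y\|_2=\|Z\|_2=1$, and divide these matrices into
$q\times q$ blocks indexed by $\Omega^2$. The quantity to be estimated is
\[
 \frac1{q^2d}\sum_{g,h,g',h'}\ \sum_{x,x'}
 \bigl\langle S_{g,h},
  (P_{x,x'}\otimes Y_{gx,g'x'}\otimes Z_{hx,h'x'})S_{g',h'}\bigr\rangle .
\]
Apply~\eqref{eq:inner} to each term. We have $\|P_{x,x'}\|_\infty\le1$, and for
fixed words Cauchy--Schwarz gives
$\sum_{x,x'}\|Y_{gx,g'x'}\|_2\|Z_{hx,h'x'}\|_2\le1$. The total error is thus at
most $d\xi=1/\ell$.

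To describe the main term, define $m\times m$ matrices
\[
 u_{x,x'}=\frac{\tr P_{x,x'}}q,\qquad
 y_{x,x'}=\frac{\tr Y_{x,x'}}{\sqrt q},\qquad
 z_{x,x'}=\frac{\tr Z_{x,x'}}{\sqrt q}.
\]
Then $\|y\|_2,\|z\|_2\le1$. Also $\|u\|_\infty\le1$, since $u$ is an average of
principal submatrices of $P$. The main term is $\Theta(\Phi y,\Phi z)$, where
\[
 (\Phi y)_{x,x'}=5^{-\ell}\sum_{g\in\Sigma^\ell}y_{gx,gx'},\qquad
 \Theta(v,w)=\sum_{x,x'}u_{x,x'}v_{x,x'}w_{x,x'} .
\]
Let $J$ have zeros on the diagonal and ones elsewhere. The action of
$\SL_2(\mathbb F_p)$ on $\Omega$ is $2$-transitive, so $I$ and $J$ span the
invariant matrices. Proposition~\ref{prop:selberg} gives
\[
 \Phi y=\frac{\tr y}mI+\alpha J+y',\qquad
 |\alpha|\le\frac1{\|J\|_2}\le\frac2m,\qquad \|y'\|_2\le\theta^\ell,
\]
and likewise for $z$. The symmetric form $\Theta$ satisfies
\[
 |\Theta(v,w)|\le\|v\|_2\|w\|_2,\qquad
 |\Theta(J,w)|\le\|u\|_2\|w\|_2\le\sqrt m\,\|w\|_2 .
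\]
Replace $\Phi y$ by $(\tr y/m)I$, and then $\Phi z$ by $(\tr z/m)I$. All four
matrices have Hilbert--Schmidt norm at most one, so each replacement changes
$\Theta$ by at most $\theta^\ell+2/\sqrt m$. What remains is
$\tr u\,\tr y\,\tr z/m^2=\tr P\,\tr Y\,\tr Z/(qm)^2$.
\end{proof}

It remains to choose the parameters uniformly. The integer $k$ below reserves
some coordinates for Section~\ref{sec:rank}.

\begin{proposition}\label{prop:explicit}
A deterministic algorithm, running in time $n^{O(1)}$, produces for each large
$n$ integers $n',k$ and an integer tensor $T\in(\CC^{n'})^{\otimes3}$ such that
\[
 n'+k\le n,\qquad n'=n-o(n),\qquad k\ge2\sqrt n .
\]
The entries of $T$ have absolute value at most $\log n$, and a positive
multiple of $T$ is $\lambda$-mixing with $\lambda<(k/n)^2=o(1)$.
\end{proposition}

\begin{proof}
For given sign tensors and rational $\xi$, condition~\eqref{eq:inner} is a
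first-order statement over the reals, and hence is decidable. Fix a Turing
machine which, for $\ell=1,2,\dots$ in turn, searches through all $q$ and all
families of $d=25^\ell$ sign tensors, and prints the first family
satisfying~\eqref{eq:inner} with $\xi=1/(\ell d)$. Each search terminates by
Lemma~\ref{lem:inner}.

On input $n$, run this machine for $\lfloor\log n\rfloor$ steps and take the
last complete family. Then $\ell\to\infty$ with $n$, and $25^\ell q^3\le\log n$
because the family has been printed. Put $k=\lceil n\ell^{-1/3}\rceil$, let $p$
be the largest prime with $n':=q(p+1)\le n-k$, and output $T=T_{\ell,p}$. The
prime number theorem gives $n'=n-o(n)$. Each entry of $T$ is a sum of at most
$25^\ell$ signs. Lemma~\ref{lem:mixing} gives $\lambda=O(1/\ell)$, which is
eventually smaller than $\ell^{-2/3}\le(k/n)^2$.
\end{proof}

\section{Proof of the border rank bound}\label{sec:border}

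We need two lemmas, neither of which involves mixing. The first replaces a
decomposition by a system of matrices with controlled norms.

\begin{lemma}\label{lem:balance}
Let $r\ge k$, and let $w_1,\dots,w_r\in\CC^k$ be vectors of which any $k$ are
linearly independent. Put $D_a=\diag((w_1)_a,\dots,(w_r)_a)$ for $1\le a\le k$.
Let $U_0\in\Mat_{n,r}(\CC)$ and $V_0\in\Mat_{r,n}(\CC)$, and let
$\kappa\ge r/k$ be an integer. Then there are complex matrices
\[
 M_a\in\Mat_{n,r},\quad N_a\in\Mat_r,\quad V\in\Mat_{r,n},\quad
 E\in\Mat_n,\quad G\in\Mat_k
\]
such that
\begin{equation}\label{eq:relations}
 M_aN_b=M_bN_a,\qquad M_aV=EU_0D_a^GV_0\qquad(1\le a,b\le k),
\end{equation}
and
\begin{align}
 \sum_aN_a^\dagger N_a&=I_r,\label{eq:b1}\\
 \sum_aN_aN_a^\dagger+VV^\dagger&=I_r+\sum_aM_a^\dagger M_a,\label{eq:b2}\\
 \sum_aM_aM_a^\dagger+EE^\dagger&=I_n,\label{eq:b3}\\
 \Gamma(M)+\Gamma(N)+\kappa GG^\dagger&=\kappa I_k.\label{eq:b4}
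\end{align}
\end{lemma}

The matrices $E$ and $G$ are allowed to be singular.

\begin{proof}
For $(K,H,E,G)\in\GL_r\times\GL_r\times\GL_n\times\GL_k$, put
\[
 M_a=EU_0D_a^GH^{-1},\qquad N_a=HD_a^GK,\qquad V=HV_0 .
\]
These satisfy~\eqref{eq:relations}, because diagonal matrices commute. Consider
the smooth function
\begin{align*}
 F={}&\sum_a\|M_a\|_2^2+\sum_a\|N_a\|_2^2+\|V\|_2^2+\|E\|_2^2
       +\kappa\|G\|_2^2\\
   &-\log|\det(HK)|^2-\log|\det E|^2-\kappa\log|\det G|^2 .
\end{align*}

We first show that $F$ is bounded below. We have
\[
 \sum_aN_a^\dagger N_a=K^\dagger\bigl((H^\dagger H)\circ B\bigr)K,
 \qquad B_{ij}=\langle Gw_i,Gw_j\rangle .
\]
Since $\tr A\ge\log\det A$ for positive definite $A$,
Proposition~\ref{prop:oppenheim} gives
\[
 \sum_a\|N_a\|_2^2\ge\log|\det(HK)|^2+\sum_{i=1}^r\log\|Gw_i\|^2,
 \qquad \|E\|_2^2\ge\log|\det E|^2 .
\]
Divide the $w_i$ into $\kappa$ groups of size at most $k$, some possibly empty,
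and complete each group to a basis with unit vectors. This adds $\kappa k-r$
vectors, each of whose images under $G$ has norm at most $\|G\|_2$. Hadamard's
inequality for the images of the $\kappa$ bases gives
\[
 \sum_{i=1}^r\log\|Gw_i\|^2+(\kappa k-r)\log\|G\|_2^2
 \ge\kappa\log|\det G|^2-C,
\]
where $C$ depends only on the bases. Therefore
\[
 F\ge\kappa\|G\|_2^2-(\kappa k-r)\log\|G\|_2^2-C,
\]
and the right side is bounded below.

Give the factor containing $K$ a left-invariant Riemannian metric, and the
other three factors right-invariant metrics. The product is complete. If the
gradient of $F$ were bounded away from zero, unit-speed gradient descent would
exist for all time and would send $F$ to $-\infty$. So there is a sequence of
points along which the gradient tends to zero.

For Hermitian $S$, differentiate $F$ at $t=0$ along each of the four curves
\[
 Ke^{tS},\qquad e^{tS}H,\qquad e^{tS}E,\qquad e^{tS}G .
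\]
The derivative is $2\tr(S\Delta)$, where $\Delta$ is the left side minus the
right side of \eqref{eq:b1}, \eqref{eq:b2}, \eqref{eq:b3} and \eqref{eq:b4},
respectively. These four differences thus tend to zero along our sequence. The
first bounds the $N_a$, the third bounds the $M_a$ and $E$, the second then
bounds $V$, and the fourth bounds $G$. Any limit point of $(M,N,V,E,G)$ has all
the required properties.
\end{proof}

For matrices as in Lemma~\ref{lem:balance}, set
\[
 \rho=\sum_aM_a^\dagger M_a,\qquad \sigma=\sum_aN_aN_a^\dagger,\qquad
 \mu=\tr\rho,\qquad \omega=\tr(\rho VV^\dagger)=\sum_a\|M_aV\|_2^2 .
\]
Taking traces in \eqref{eq:b1}--\eqref{eq:b4} gives
\begin{equation}\label{eq:masses}
 \|V\|_2^2=\mu,\qquad \|E\|_2^2=n-\mu,\qquad
 \|G\|_2^2=k-\frac{r+\mu}\kappa .
\end{equation}
Positivity in \eqref{eq:b3} and \eqref{eq:b4} gives
\begin{equation}\label{eq:norms}
 \|E\|_\infty\le1,\qquad\|G\|_\infty\le1,\qquad
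 \|\Gamma(M)\|_\infty\le\kappa .
\end{equation}
The second lemma bounds $\mu$, and so prevents $E$ from being negligible.

\begin{lemma}\label{lem:trace}
With this notation,
\[
 \|\rho\|_2^2\le\sqrt{rn}+\omega,\qquad
 \mu\le\frac{r}{1+\sqrt{r/n}}+\omega .
\]
\end{lemma}

\begin{proof}
Using $M_aN_b=M_bN_a$, then~\eqref{eq:cs}, and then \eqref{eq:b1}
and~\eqref{eq:b3}, we find
\begin{align*}
 \tr(\rho\sigma)&=\sum_{a,b}\|M_aN_b\|_2^2
 =\sum_{a,b}\langle M_bN_a,M_aN_b\rangle
 =\sum_{a,b}\tr\bigl(M_b^\dagger M_a\,N_bN_a^\dagger\bigr)\\
 &\le\Bigl\|\sum_aM_aM_a^\dagger\Bigr\|_2
     \Bigl\|\sum_aN_a^\dagger N_a\Bigr\|_2\le\sqrt{rn}.
\end{align*}
Put $\nu=\mu-\omega=\tr\bigl(\rho(I-VV^\dagger)\bigr)$.
Equation~\eqref{eq:b2} reads $\sigma=I-VV^\dagger+\rho$, so
$\tr(\rho\sigma)=\nu+\|\rho\|_2^2$. Hence
\[
 \|\rho\|_2^2\le\sqrt{rn}-\nu,
\]
which implies the first claim. Pairing the same equation with $VV^\dagger$
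gives $0\le\tr(\sigma VV^\dagger)=\mu-\|VV^\dagger\|_2^2+\omega$. Hence
\[
 \|I-VV^\dagger\|_2^2=r-2\mu+\|VV^\dagger\|_2^2\le r-\nu .
\]
By Cauchy--Schwarz, $\nu^2\le(\sqrt{rn}-\nu)(r-\nu)$. This rearranges to
$\nu(r+\sqrt{rn})\le r\sqrt{rn}$, which is the second claim.
\end{proof}

We now bring in the mixing property.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We may assume that $c>3$. The inequality $x<1+\sqrt x$ holds for
$0<x<(3+\sqrt5)/2$. So we can fix $\delta,\eta\in(0,1/5)$ such that
$x=c-1+\delta$ satisfies
\[
 \frac{x}{1+\sqrt x}<1-5\eta .
\]
Put $\kappa=\lceil8/\delta\rceil$ and $\zeta=\sqrt{\eta/2}$. These constants
depend only on $c$. Let $0<\lambda\le1$, and suppose that some
$(\lambda/2)$-mixing tensor has border rank at most $R=\lfloor cn\rfloor$. We
derive a contradiction when $\lambda$ is small and $n$ is large.

\emph{Substitution.}
The least admissible mixing parameter is a continuous function of the tensor.
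After a perturbation we therefore have a $\lambda$-mixing tensor
\[
 T=\sum_{i=1}^Rx_i\otimes y_i\otimes z_i
\]
in which any $n$ of the $x_i$ are linearly independent. Put
$k=\lceil\delta n\rceil$ and $r=R-n+k$. Then $r/n\to x$, so for large $n$
\[
 k\le r\le3n,\qquad \frac r{1+\sqrt{r/n}}\le(1-5\eta)n .
\]
Let $G_0$ be a $k\times n$ matrix with orthonormal rows whose kernel is spanned
by $x_{r+1},\dots,x_R$. Any $k$ of the vectors $w_i=G_0x_i$, $i\le r$, are
independent. Let $U_0$ have columns $y_i$, and let $V_0$ have rows
$\zeta z_i^{\mathsf T}$, for $i\le r$. With $D_a$ as in
Lemma~\ref{lem:balance}, the slices of $T$ satisfy
$U_0D_aV_0=\zeta X_a^{G_0}$.

\emph{Scaling.}
Apply Lemma~\ref{lem:balance}, and write $\widetilde X_a=X_a^{GG_0}$. Then
\begin{equation}\label{eq:visible}
 M_aV=\zeta E\widetilde X_a .
\end{equation}
By~\eqref{eq:norms}, the estimate~\eqref{eq:slices} applies to the
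$\widetilde X_a$, and $\omega\le\zeta^2\|T\|^2\le\eta n$.
Lemma~\ref{lem:trace} and~\eqref{eq:masses} now give
\begin{equation}\label{eq:sizes}
 \|\rho\|_2^2\le2n,\qquad \|V\|_2^2\le(1-4\eta)n,\qquad
 \|E\|_2^2\ge4\eta n,\qquad \frac{\delta n}2\le\|GG_0\|_2^2\le n .
\end{equation}

\emph{Factoring part of $V$ through $\sigma$.}
Let $\mathcal H\subseteq\CC^r$ be spanned by the eigenvectors of $\sigma$ with
eigenvalue at least $\eta$. By~\eqref{eq:b2}, $VV^\dagger\succeq I-\sigma$.
Taking the trace over $\mathcal H^\perp$ gives
$(1-\eta)\dim\mathcal H^\perp\le(1-4\eta)n$, and so
$\dim\mathcal H^\perp\le(1-3\eta)n$. The preimage of $\mathcal H$ under $V$
therefore has dimension at least $3\eta n$. Moreover, at most $\eta n$ singular
values of $V$ exceed $\eta^{-1/2}$. Thus there is an orthogonal projection $Q$
on $\CC^n$ such that
\[
 \tr Q\ge2\eta n,\qquad \operatorname{im}(VQ)\subseteq\mathcal H,\qquad
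 \|VQ\|_\infty\le\eta^{-1/2}.
\]
Inverting $\sigma$ on $\mathcal H$ produces $W\in\Mat_{r,n}(\CC)$ with
$\sigma W=VQ$, $WQ=W$ and $\|W\|_\infty\le\eta^{-3/2}$.
By~\eqref{eq:visible} and~\eqref{eq:relations},
\begin{equation}\label{eq:swap}
 \zeta E\widetilde X_aQ=M_a\sigma W
 =\sum_bM_aN_bN_b^\dagger W=\sum_bM_bN_aN_b^\dagger W .
\end{equation}

\emph{Two estimates.}
Let $\Lambda=\sum_a\|E\widetilde X_aQ\|_2^2$. Applying~\eqref{eq:slices} with
$Y=E^\dagger E$ and $Z=Q$, and using~\eqref{eq:sizes}, we get
\begin{equation}\label{eq:lower}
 \Lambda\ge(4\delta\eta^2-\lambda)n .
\end{equation}

For an upper bound, put $s_b=M_b^\dagger E$ and $t_b=W^\dagger N_b$. Pair
\eqref{eq:swap} with $E\widetilde X_aQ$ and sum over $a$. Since
$QW^\dagger=W^\dagger$, this gives
\[
 \zeta\Lambda=\sum_a\Bigl\langle\sum_bs_b\widetilde X_at_b,\,N_a\Bigr\rangle .
\]
As $\sum_a\|N_a\|_2^2=r$, Cauchy--Schwarz yields $\zeta^2\Lambda^2\le r\,\Xi$,
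where
\[
 \Xi=\sum_a\Bigl\|\sum_bs_b\widetilde X_at_b\Bigr\|_2^2
 =\sum_{b,b'}\sum_a\tr\bigl(\widetilde X_a^\dagger\,s_{b'}^\dagger s_b\,
   \widetilde X_a\,t_bt_{b'}^\dagger\bigr).
\]
Apply~\eqref{eq:slices} for each pair $(b,b')$, and add the errors
using~\eqref{eq:cs}:
\[
 \Xi\le\frac1n\tr\bigl(\Gamma(s)\Gamma(t)^{\mathsf T}\bigr)
 +\lambda\Bigl\|\sum_bs_bs_b^\dagger\Bigr\|_2
         \Bigl\|\sum_bt_b^\dagger t_b\Bigr\|_2 .
\]
From~\eqref{eq:norms}, \eqref{eq:b1} and the bound on $W$,
\[
 \|\Gamma(s)\|_\infty\le\kappa,\qquad
 \sum_bs_bs_b^\dagger\preceq\rho,\qquad
 \sum_bt_b^\dagger t_b\preceq\eta^{-3}I_r .
\]
In particular $\tr\Gamma(t)\le\eta^{-3}r$, and so
\[
 \Xi\le\frac{\kappa r}{\eta^3n}+\frac{\lambda\sqrt{2nr}}{\eta^3}
 \le\frac{3(\kappa+\lambda n)}{\eta^3}.
\]
Combining this with~\eqref{eq:lower}, $r\le3n$ and $\zeta^2=\eta/2$, we obtain
\[
 4\delta\eta^2-\lambda\le\frac\Lambda n
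 \le\frac{\sqrt{18}}{\eta^2}\sqrt{\lambda+\frac\kappa n}.
\]
This is false when $\lambda$ is small enough and $n$ is large enough in terms
of $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:border}]
Let $T_n$ be the tensor of Proposition~\ref{prop:explicit}, padded with zeros.
Border rank is unchanged by padding and by nonzero scalar multiples. Since
$\lambda\to0$ and $n'/n\to1$, Theorem~\ref{thm:criterion} gives
$\liminf\BR(T_n)/n\ge(5+\sqrt5)/2$.
\end{proof}

The bound $3.6n$ mentioned in the introduction follows in the same way from
Lemma~\ref{lem:mixing}, with one sufficiently large $\ell$ and $p\to\infty$.

\section{Proof of the rank bound}\label{sec:rank}

In this section tensors are viewed as trilinear forms. Fix integers $n,k$ with
$2\sqrt n\le k\le n/2$, and a $\lambda$-mixing tensor $T\in(\CC^n)^{\otimes3}$
with $\lambda<(k/n)^2$.

\begin{definition}\label{def:hat}
Let $A_0,B_0$ be copies of the coordinate subspace $\CC^k\subseteq\CC^n$, and
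let $A_1,B_1,C$ be copies of $\CC^n$. Define a trilinear form on
$(A_0\oplus A_1)\times(B_0\oplus B_1)\times C$ by
\[
 \widehat T\bigl((x_0,x),(y_0,y),z\bigr)=T(x_0,y,z)+T(x,y_0,z).
\]
\end{definition}

\begin{theorem}\label{thm:hat}
We have $\TR(\widehat T)>4n-7k$.
\end{theorem}

The proof uses mixing only through the next two lemmas.

\begin{lemma}\label{lem:zero}
The form $T$ does not vanish identically on any product of three subspaces of
dimension at least $k$.
\end{lemma}

\begin{proof}
We may take all three dimensions equal to $k$. Let $P,Y,Z$ be the orthogonal
projections onto the complex conjugates of the subspaces. Vanishing would give
$(P\otimes Y\otimes Z)T=0$, and hence $k^3/n^2\le\lambda k$.
\end{proof}

\begin{lemma}\label{lem:twisted}
Let $\mathcal K,\mathcal L\subseteq\CC^n\oplus\CC^n=\CC^n\otimes\CC^2$ have
dimension at least $4k$. Suppose that
$\dim\bigl(\mathcal K\cap(\CC^n\otimes v)\bigr)<2k$ for every nonzero
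$v\in\CC^2$. Then
\[
 T(x_0,y,z')\ne T(x_0,y',z)
\]
for some $x_0\in A_0$, $(y,y')\in\mathcal K$ and $(z,z')\in\mathcal L$.
\end{lemma}

\begin{proof}
The hypotheses and the conclusion are unchanged when an element of $\SL_2(\CC)$
acts on both $\mathcal K$ and $\mathcal L$. Let $d=\dim\mathcal K$ and
$d'=\dim\mathcal L$, and let $w\in\bigwedge^d(\CC^n\otimes\CC^2)$ be the wedge
of a basis of $\mathcal K$. Consider a one-parameter subgroup with eigenvectors
$v_+,v_-$ of weights $1,-1$. Extending a basis of
$\mathcal K\cap(\CC^n\otimes v_-)$ to one of $\mathcal K$ shows that $w$ has a
nonzero component of weight
$d-2\dim\bigl(\mathcal K\cap(\CC^n\otimes v_-)\bigr)>0$. Symmetrically, it has
one of negative weight. By Proposition~\ref{prop:hm} the orbit of $w$ is
closed, so we may assume that $w$ has minimal norm in its orbit.

Let $P$, $(Y_{st})$ and $(Z_{st})$ be the orthogonal projections onto the
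conjugates of $A_0$, $\mathcal K$ and $\mathcal L$, the last two written as
$2\times2$ block matrices. Minimality says that the projection onto
$\mathcal K$ is orthogonal to $I\otimes S$ for every traceless Hermitian $S$.
Thus $\tr Y_{st}=\delta_{st}\,d/2$.

If the conclusion fails, the tensor product of the three projections
annihilates $T\otimes(e_1\otimes e_2-e_2\otimes e_1)$. Pairing with this vector
and applying Definition~\ref{def:mixing} and Cauchy--Schwarz gives
\[
 0=\sum_{s,t=1}^2(-1)^{s+t}
   \langle T,(P\otimes Y_{st}\otimes Z_{3-s,3-t})T\rangle
 \ge\frac{kdd'}{2n^2}-\lambda\sqrt{dd'} .
\]
Since $\sqrt{dd'}\ge4k$, this contradicts $\lambda<(k/n)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hat}]
Suppose that $\widehat T=\sum_{i=1}^ra_i\otimes b_i\otimes c_i$ for linear
forms $a_i,b_i,c_i$, with $r\le4n-7k$.

\emph{Substitution.}
By Lemma~\ref{lem:zero}, applied to $T(x,y_0,z)$, the common kernel of the
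$a_i$ in $A_1$ has dimension less than $k$. Choose a set $\mathcal I$ of $n-2k$
indices whose forms $a_i$ are independent on $A_1$, and let $A'\subseteq A_1$
be their common kernel. As long as more than $k$ of the nonzero restrictions
$a_i|_{A'}$ are mutually proportional, add one of their indices to $\mathcal I$
and update $A'$. Each step lowers $\dim A'$ by one and makes more than $k$
further restrictions zero. So there are at most $r/k\le k$ steps, and at the
end $\dim A'\ge k$. Put
\[
 \mathcal J=\{1,\dots,r\}\setminus\mathcal I,\qquad
 \mathcal S=\{i:a_i|_{A'}\ne0\}\subseteq\mathcal J .
\]
Then $|\mathcal J|\le3n-5k$.

The forms indexed by $\mathcal I$ are still independent on $A_1$. For each
$x_0\in A_0$ we can therefore choose $x\in A_1$, linearly in $x_0$, so that
they all vanish at $(x_0,x)$. Setting $y_0=0$ gives linear forms $a_i'$ with
\begin{equation}\label{eq:data}
 T(x_0,y,z)=\sum_{i\in\mathcal J}a_i'(x_0)b_i(y)c_i(z)
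 \qquad(x_0\in A_0,\ y\in B_1,\ z\in C).
\end{equation}

\emph{The zero block.}
Let $\mathcal B,\mathcal C\subseteq\CC^{\mathcal S}$ be the images of $B_1$ and
$C$ under $(b_i)_{i\in\mathcal S}$ and $(c_i)_{i\in\mathcal S}$. Call their
dimensions $\beta$ and $\gamma$. If $z$ maps to zero in $\mathcal C$, then
$T(x,y_0,z)=0$ for all $x\in A'$ and $y_0\in B_0$. Lemma~\ref{lem:zero}
therefore gives $\gamma>n-k$.

Choose generic $u,v\in A'$. Then $a_i(u)\ne0$ for $i\in\mathcal S$, and by the
choice of $A'$ the ratios $f_i=a_i(v)/a_i(u)$ take each value at most $k$
times. Let $f$ act on $\CC^{\mathcal S}$ by coordinatewise multiplication, and
equip $\CC^{\mathcal S}$ with the nondegenerate diagonal bilinear form with
coefficients $a_i(u)$. The form $\widehat T$ vanishes on
$A_1\times B_1\times C$. Evaluating at $u$ and at $v$ shows that
$\mathcal B+f\mathcal B$ is orthogonal to $\mathcal C$, and that
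$\mathcal C+f\mathcal C$ is orthogonal to $\mathcal B$. Hence
\begin{equation}\label{eq:products}
 \dim(\mathcal B+f\mathcal B)\le|\mathcal S|-\gamma,\qquad
 \dim(\mathcal C+f\mathcal C)\le|\mathcal S|-\beta .
\end{equation}

We claim that $\beta>n-k$ as well. By~\eqref{eq:products},
$\beta+|\mathcal J\setminus\mathcal S|\le|\mathcal J|-\gamma\le2n-4k$. If
$\beta\le n-k$, we could split $\mathcal J\setminus\mathcal S$ into sets
$\mathcal J_1,\mathcal J_2$ with $\beta+|\mathcal J_1|\le n-k$ and
$|\mathcal J_2|\le n-k$. Impose $b_i(y)=0$ for
$i\in\mathcal S\cup\mathcal J_1$, and $c_i(z)=0$ for $i\in\mathcal J_2$. This
leaves subspaces of dimension at least $k$ on which~\eqref{eq:data} vanishes,
contrary to Lemma~\ref{lem:zero}.

\emph{The contradiction.}
Extend $f$ to $\mathcal J$ using new, pairwise distinct values, and define
\begin{align*}
 \mathcal K&=\{(y,y')\in B_1\oplus B_1:
     b_i(y')=f_ib_i(y)\text{ for all }i\in\mathcal J\},\\
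 \mathcal L&=\{(z,z')\in C\oplus C:
     c_i(z')=f_ic_i(z)\text{ for all }i\in\mathcal J\}.
\end{align*}
The equations for $\mathcal K$ have rank at most
\[
 \dim(\mathcal B+f\mathcal B)+|\mathcal J\setminus\mathcal S|
 \le|\mathcal J|-\gamma\le2n-4k .
\]
So $\dim\mathcal K\ge4k$, and in the same way $\dim\mathcal L\ge4k$.

Fix $(s,t)\ne(0,0)$. If $(sy,ty)\in\mathcal K$, then $(t-sf_i)b_i(y)=0$ for all
$i\in\mathcal J$. The factor $t-sf_i$ vanishes for at most $k$ indices.
By~\eqref{eq:data} and Lemma~\ref{lem:zero}, the common kernel in $B_1$ of all
the $b_i$ with $i\in\mathcal J$ has dimension less than $k$. So the vectors $y$
with $(sy,ty)\in\mathcal K$ form a space of dimension less than $2k$.

Thus $\mathcal K$ and $\mathcal L$ satisfy the hypotheses of
Lemma~\ref{lem:twisted}. But for $(y,y')\in\mathcal K$ and
$(z,z')\in\mathcal L$, equation~\eqref{eq:data} gives
\[
 T(x_0,y,z')=\sum_{i\in\mathcal J}f_i\,a'_i(x_0)b_i(y)c_i(z)=T(x_0,y',z),
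\]
contradicting that lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Take $n'$, $k$ and $T$ from Proposition~\ref{prop:explicit}. For large $n$, a
multiple of $T$ satisfies the hypotheses of this section with $n'$ in place of
$n$. The integer tensor $\widehat T$ has format $(n'+k)\times(n'+k)\times n'$,
so it can be padded with zeros to a tensor $T'_n\in(\CC^n)^{\otimes3}$.
Theorem~\ref{thm:hat} gives $\TR(T'_n)>4n'-7k=4n-o(n)$.
\end{proof}

\end{document}
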